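\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{innerthm}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fP}{\mathfrak P}
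\newcommand{\fS}{\mathfrak S}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fV}{\mathfrak V}
\newcommand{\Qup}{\mathsf Q}
\newcommand{\Kup}{\mathsf K}
\newcommand{\cc}{\mathsf c}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Res}{\operatorname{Res}}

\title{Wall-crossing for logarithmic quasimaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a wall-crossing formula between the logarithmic quasimap and logarithmic Gromov--Witten theories of a GIT quotient relative to a simple normal crossings divisor. The formula holds in every genus and for all contact orders, and solves a problem raised by Battistella--Nabijou and Shafi. The corrections are punctured invariants, governed by a logarithmic $I$-function. They vanish for logarithmic Fano pairs. For logarithmic Calabi--Yau pairs they are insertions of a piecewise linear function, which is absent from the $I$-function of multi-root stacks. The proof combines a residue formula for weighted blowups with a subdivision of the space of tropical maps.
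\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent Let $X=W/\!\!/G$ be a smooth projective GIT quotient and $D=D_1+\dots+D_r$ a simple normal crossings divisor, cut out by sections of line bundles on the stack $[W/G]$. Curves in $X$ with prescribed tangency along $D$ can be counted in two ways. Logarithmic stable maps allow the curve to sprout rational tails. Logarithmic quasimaps forbid tails, and allow the map to acquire base points instead. We compare the two virtual classes.

\subsection{Wall-crossing}
If $D$ is empty, the two theories differ by a change of variables that is read off from the small $I$-function. This was conjectured by Ciocan-Fontanine--Kim. It was proved in all genera for complete intersections in projective space in~\cite{CFK20,CJR}, and in general by Zhou~\cite{Zho22}.

Battistella--Nabijou~\cite{BN21} introduced relative quasimaps in genus zero, for a smooth very ample divisor in a toric variety. They identified the relative $I$-function of Fan--Tseng--You~\cite{FTY19} with a generating function of quasimap invariants, and proposed wall-crossing as a route to logarithmic Gromov--Witten invariants. Shafi~\cite{Sha} constructed logarithmic quasimap theory for normal crossings divisors in all genera, with the same goal. The comparison itself has remained conjectural, see~\cite{CMS}.

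\smallskip\noindent
{\bf The logarithmic wall-crossing problem.} {\it Express the difference between the virtual classes of logarithmic quasimaps and logarithmic stable maps to $(X|D)$ in terms of universal genus zero data and classes of lower degree.}

\subsection{Results}
Write $d_i(\gamma)=D_i\cdot\gamma$. Removing a base point of class $\gamma$ leaves a marked point with contact orders $-d_i(\gamma)$, which we call a \emph{puncture}. Tropically, the puncture has a height $t_i$ in the direction of each $D_i$. The key quantity is the piecewise linear function
\[
m=\min\{\,t_i/d_i(\gamma)\ :\ d_i(\gamma)>0\,\},
\]
which is the length of the longest tail of class $\gamma$ that can be attached there. In \S\ref{sec: setup} we use it to define a virtual class on the space $\Kup_{\beta_1,\dots,\beta_k}$ of stable maps of class $\beta-\sum\beta_j$ with $k$ punctures. We also define a logarithmic $I$-function. If the $d_i(\gamma)$ are nonnegative and not all zero, its coefficients are
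\begin{equation}\label{eq: intro I}
I^{\log}_\gamma(z)=I_\gamma(z)\cdot\frac{\prod_{i=1}^r\prod_{w=1}^{d_i(\gamma)}(D_i+wz)}{z+m+\psi},
\end{equation}
where $I_\gamma$ is the coefficient of the small $I$-function of $X$. Let $\mu_\gamma$ be the polynomial part of $zI^{\log}_\gamma(z)$, evaluated at $z=-\psi$.

\begin{mainthm}{X}\label{thm: X}
In every genus and for all contact orders, suppressing pushforwards to the space of quasimaps to projective space, we have
\[
[\Qup(X|D,\beta)]^{\vir}=[\Kup(X|D,\beta)]^{\vir}+\sum_{k\geq1}\frac1{k!}\sum_{\beta_1,\dots,\beta_k}\mu_{\beta_1}\cdots\mu_{\beta_k}\cap[\Kup_{\beta_1,\dots,\beta_k}]^{\vir}.
\]
\end{mainthm}

The precise statement, with its inverse, is Theorem~\ref{thm: main}. It requires no positivity of $X$ or $D$, and it is compatible with all primary and descendent insertions. Positivity does simplify the formula. Let $\cc(\gamma)$ be the degree on $\gamma$ of the logarithmic anticanonical bundle of $[W/G]$.

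\begin{mainthm}{Y}\label{thm: Y}
Suppose that $\cc(\gamma)\geq1$ for every nonzero effective class $\gamma$, and that $\cc(\gamma)\geq2$ if no $d_i(\gamma)$ is positive. Then the logarithmic quasimap and logarithmic Gromov--Witten invariants of $(X|D)$ agree in all genera.
\end{mainthm}

For a complete intersection in projective space and a nonempty union of hypersurface sections, the hypothesis says that the degrees of all the equations sum to at most the dimension of the projective space. This is the logarithmic Fano range, and it is sharp, see Example~\ref{ex: sharp}. In the borderline case the corrections are explicit.

\begin{mainthm}{Z}\label{thm: Z}
Let $X\subseteq\PP^N$ be a complete intersection of degrees $g_1,\dots,g_s$, and let the $D_i$ have degrees $e_1,\dots,e_r$, with $r\geq1$ and $\sum g_a+\sum e_i=N+1$. Then Theorem~\ref{thm: X} holds with
\[
\mu_b=\frac{\prod_a(g_ab)!\,\prod_i(e_ib)!}{(b!)^{N+1}}
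\]
at a puncture of degree $b$. Such a puncture enters the virtual class through the divisor $\frac1b\min_i(t_i/e_i)$.
\end{mainthm}

\subsection{Tails, subdivisions and further questions}
We trade tails for base points one degree at a time. As in~\cite{Zho22}, we work on the Artin stack of quasimaps in which both are permitted. This stack has recently been studied by Stephens~\cite{Ste}, with a view to non-abelian localisation. For projective space we prove a residue formula of Kalkman type~\cite{Kal95} that is valid for \emph{every} Chow class on this stack. It can be checked on cycles, where it becomes \'etale local, so we need no master space. For $D$ empty this gives a short proof of Zhou's theorem for projective manifolds.

The logarithmic content is the computation of the residue. Attaching a tail imposes one condition for each $D_i$, and these conditions do not intersect properly. We subdivide the base until the fine and saturated fibre product becomes a schematic one. This device goes back to Abramovich--Karu~\cite{AK00}, and was applied to the failure of such product formulas by Nabijou--Ranganathan~\cite{NR22}. Here the subdivision turns $r$ conditions into the single condition that the length of the tail is at most $m$.

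We do not treat orbifold targets. We also leave open the evaluation of the quasimap side.

\begin{problem}
Evaluate the punctured quasimap classes in Theorem~\ref{thm: Z} in closed form, in genus zero and one.
\end{problem}

\subsection*{Conventions}
We work over $\mathbb C$, with fine and saturated logarithmic structures. Chow groups are those of Kresch~\cite{Kre99} with rational coefficients, and proper pushforwards are as in \cite[Appendix~B]{BS22}. Virtual pullback is functorial, and commutes with Gysin maps, flat pullback and proper pushforward~\cite{Man12}. Stacks of prestable curves are tacitly replaced by large open substacks of finite type. A section $f$ of a characteristic sheaf determines a line bundle $\OO(f)$ with a section. We write $f^!$ for the associated Gysin map, and $f$ for the first Chern class. Laurent series are expanded at $z=\infty$. The polynomial part is $[\ \cdot\ ]_+$, and $\Res_z$ is the coefficient of $z^{-1}$.

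\section{Quasimaps, punctures, \texorpdfstring{$I$}{I}-functions}\label{sec: setup}

\subsection{Setup: the target}
We adopt the hypotheses of~\cite{CKM14}. The variety $W$ is affine with local complete intersection singularities, and $G$ is reductive. The semistable locus is smooth, $G$ acts freely on it, and the quotient $X$ is projective of positive dimension. Put $\fX=[W/G]$. After replacing the polarisation by a multiple, we fix a morphism
\[
\fX\to[\Aff^{N+1}/\Gm]
\]
which embeds $X$ in $\PP^N$, and for which the preimage of the origin is the unstable locus.

Each $D_i$ is smooth, possibly disconnected, and is cut out on $X$ by a section $s_i$ of a line bundle $L_i$ on $\fX$. Let $\cA=[\Aff^1/\Gm]$. The sections define a morphism $\fX\to\cA^r$ which is smooth on $X$. Let $\TT$ be its tangent complex, so that $\TT|_X$ is the logarithmic tangent bundle.

A \emph{quasimap} is a morphism $u$ from a prestable curve to $\fX$ that sends all special points, and all but finitely many points, into $X$. It induces a line bundle $L$ with sections $y=(y_0,\dots,y_N)$. The \emph{length} of a base point is the order of vanishing of $y$ there. Classes of quasimaps are called \emph{effective}, and there are finitely many of each degree~\cite[\S3.2]{CKM14}. For such a class $\gamma$ let $\deg\gamma$, $d_i(\gamma)$ and $\cc(\gamma)$ be the degrees of $L$, $u^\star L_i$ and $u^\star\TT$. We call $\gamma$ \textbf{positive} if some $d_i(\gamma)$ is positive, and we put
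\[
X_\gamma=\bigcap_{d_i(\gamma)\neq0}D_i .
\]

\subsection{Setup: moduli spaces}\label{sec: moduli}
Fix a genus $g$, a nonzero class $\beta$, and $n$ markings with nonnegative contact orders summing to the $d_i(\beta)$. Assume that $2g-2+n>0$ or $(g,n)=(0,2)$.

A \emph{tail} is a smooth rational component whose only special point is a node. For an integer $b\geq0$, a quasimap is \textbf{$b$-stable} if its base points have length at most $b$, its tails have degree greater than $b$, and its components of degree zero are stable. These are the chambers of $\epsilon$-stability. The moduli space $\Qup^b_{g,n}(X,\beta)$ is a proper Deligne--Mumford stack~\cite{CKM14}. For $b=0$ it is the space of stable maps. For $b\geq\deg\beta$ it is the space of quasimaps, and we write $b=\infty$.

Let $\fM(\cA^r)$ be the stack of prestable curves with a morphism to $\cA^r$. Let $\fM_n$ be the stack of logarithmic maps to $\cA^r$ with the given contact orders. We use the following facts.
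\begin{enumerate}
\item The stack $\fM_n$ is logarithmically smooth of pure dimension $3g-3+n$~\cite{AW18}. Forgetting the logarithmic structure is proper and representable~\cite{AC14,ACMW17,GS13}.
\item The stack of quasimaps carries a perfect obstruction theory over $\fM(\cA^r)$, dual to $R\pi_\star u^\star\TT$~\cite{CKM14,Sha}.
\item The stack of quasimaps to $X$ of a given class is proper over the stack of quasimaps to $\PP^N$ with the same domain. This follows from the boundedness and extension results of \cite[\S\S3--4]{CKM14}: the limiting map to $X$ is defined away from the base points, and the $G$-bundle and its section extend across smooth points of the central fibre.
\end{enumerate}
The space of logarithmic $b$-stable quasimaps is $\Qup^b_{g,n}(X,\beta)\times_{\fM(\cA^r)}\fM_n$. Its virtual class is the virtual pullback of $[\fM_n]$. For $b=0$ this is the logarithmic Gromov--Witten class~\cite{AW18}, and for $b=\infty$ it is Shafi's class~\cite{Sha}.

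\subsection{Punctures}\label{sec: punctures}
Let $\bb=(\beta_1,\dots,\beta_k)$ be a sequence of nonzero effective classes. Put $\beta_0=\beta-\sum\beta_j$ and $d_{ij}=d_i(\beta_j)$. Let $\fM_{n+k}$ be the stack of logarithmic maps with further markings $x_1,\dots,x_k$ of contact order zero. Such a map is a tuple $(f_1,\dots,f_r)$ of sections of the characteristic sheaf of the curve. Near $x_j$, the section $f_i$ is pulled back from a section $t_{ij}$ on the base. If $\beta_j$ is positive, put
\[
m_j=\min\{\,t_{ij}/d_{ij}\ :\ d_{ij}>0\,\}.
\]
This function of $(t_{1j},\dots,t_{rj})$ becomes linear and integral after subdividing the orthant and passing to a sublattice of finite index. Pulling back these operations for all $j$ produces a proper, birational, logarithmically \'etale morphism
\[
\fM^\dagger_{\bb}\to\fM_{n+k}
\]
on whose source each $m_j$ is a section of the characteristic sheaf. Let $\fP_{\bb}\subseteq\fM^\dagger_{\bb}$ be the common vanishing locus of the $m_j$, with the class
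\[
[\fP_{\bb}]=\prod_{\beta_j\text{ positive}}m_j^!\ [\fM^\dagger_{\bb}].
\]
Over $\fP_{\bb}$, the section of $\OO(f_i)$ vanishes in a neighbourhood of $x_j$ whenever $d_{ij}>0$. It therefore determines a unique section of
\begin{equation}\label{eq: twist}
\OO(f_i)\Big(-\sum_j d_{ij}x_j\Big),
\end{equation}
obtained by dividing or multiplying by the equations of the $x_j$. This defines a morphism $\fP_{\bb}\to\fM(\cA^r)$. It is proper by fact (1), because twisting by $x_j$ identifies sections of the smaller line bundle with a closed substack of sections of the larger one.

\begin{definition}
The space of \textbf{punctured $b$-stable quasimaps} is
\[
\Qup^b_{\bb}=\Qup^b_{g,n+k}(X,\beta_0)\times_{\fM(\cA^r)}\fP_{\bb}.
\]
Its virtual class is the virtual pullback of $[\fP_{\bb}]$. We write $\Kup_{\bb}=\Qup^0_{\bb}$.
\end{definition}

These are proper Deligne--Mumford stacks. The puncture $x_j$ has a cotangent class $\psi_j$ and an evaluation map to $X_{\beta_j}$.

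\begin{remark}
Negative contact orders were introduced into logarithmic geometry in~\cite{ACGS}. The idea of obtaining a virtual class for them by a Gysin map is due to Battistella--Nabijou--Ranganathan~\cite{BNR}. What is particular to our class is the use of one divisor $m_j$ for each puncture, however many of the $D_i$ it meets.
\end{remark}

\subsection{The logarithmic \texorpdfstring{$I$}{I}-function}\label{sec: I}
Let $\gamma$ be a nonzero effective class. Let $\cT_\gamma$ be the space of quasimaps $u\colon\PP^1\to\fX$ of class $\gamma$ such that $\infty$ is not a base point, and $s_i\circ u=0$ whenever $d_i(\gamma)\neq0$. The induced map $\PP^1\to\cA^r$ is determined by $u(\infty)$. Hence evaluation at $\infty$,
\[
\ev\colon\cT_\gamma\to X_\gamma,
\]
has a perfect obstruction theory dual to $R\Gamma(u^\star\TT(-\infty))$, of virtual relative dimension $\cc(\gamma)$. Let $\Gm$ act on $\PP^1$ fixing $0$ and $\infty$, and let $z$ be the weight of the cotangent line at $\infty$. The fixed locus of $\cT_\gamma$ is proper, and we put
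\[
J_\gamma(z)=\ev_\star\frac{[\cT_\gamma^{\Gm}]^{\vir}}{e(N^{\vir})}\in A^\star(X_\gamma)[z,z^{-1}].
\]
This is homogeneous of degree $-\cc(\gamma)$. With $D$ empty, the same construction gives the coefficient $I_\gamma(z)$ of the small $I$-function~\cite{CFK14}.

\begin{lemma}\label{lem: nef}
If all $d_i(\gamma)$ are nonnegative, then $J_\gamma(z)=I_\gamma(z)\prod_i\prod_{w=1}^{d_i(\gamma)}(D_i+wz)$ on $X_\gamma$.
\end{lemma}

\begin{proof}
Among quasimaps with $u(\infty)\in X_\gamma$, the space $\cT_\gamma$ is the zero locus of an equivariant section of $\bigoplus_iH^0(u^\star L_i(-\infty))$. The triangle $\TT\to T_{\fX}\to\bigoplus_i[\OO\to L_i]$ shows that the virtual classes differ by its Euler class. The Chern roots of this bundle are the classes $D_i+wz$.
\end{proof}

\begin{definition}
At a puncture of class $\gamma$, with divisor $m$ and cotangent class $\psi$, put
\[
I^{\log}_\gamma(z)=\begin{cases}J_\gamma(z)/(z+m+\psi)&\gamma\text{ positive},\\ J_\gamma(z)&\text{otherwise},\end{cases}
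\qquad
\mu_\gamma=\big[zI^{\log}_\gamma(z)\big]_+\Big|_{z=-\psi}.
\]
Classes on $X_\gamma$ are pulled back by evaluation.
\end{definition}

Lemma~\ref{lem: nef} gives the formula \eqref{eq: intro I}.

\subsection{The statement}
Let $\Qup_0\subseteq\Qup^\infty_{g,n}(\PP^N,\deg\beta)$ be the closed substack where each marking maps to the stratum of $X$ prescribed by its contact orders. There is a proper morphism $\Qup^b_{\bb}\to\Qup_0$. It passes to the induced quasimap to $\PP^N$, replaces each $x_j$ by a base point of length $\deg\beta_j$, and contracts unmarked rational trees to base points~\cite[\S3.2]{CFK14}. It preserves the evaluation maps and cotangent lines at the $n$ markings. Let
\[
\Omega^b(\bb)\in A_\star(\Qup_0)
\]
be the pushforward of $\mu_{\beta_1}\cdots\mu_{\beta_k}\cap[\Qup^b_{\bb}]^{\vir}$, where $\mu_{\beta_j}$ is inserted at $x_j$. It is symmetric in the $\beta_j$, and is zero unless $\beta_0$ is effective.

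\begin{theorem}\label{thm: main}
Summing over sequences $\bb$ of length $k$, we have
\[
\Omega^\infty(\varnothing)=\sum_{k\geq0}\frac1{k!}\sum_{\bb}\Omega^0(\bb),
\qquad
\Omega^0(\varnothing)=\sum_{k\geq0}\frac{(-1)^k}{k!}\sum_{\bb}\Omega^\infty(\bb).
\]
\end{theorem}

\section{Crossing a wall I: residues}\label{sec: residues}

\noindent This section concerns quasimaps to $\PP^N$, and involves no logarithmic structures. We compare the restrictions of an arbitrary Chow class to the two sides of a wall.

\subsection{Semistable quasimaps}
Fix $b\geq1$. Call a quasimap \textbf{semistable} if it satisfies the conditions for $b$-stability, except that tails of degree exactly $b$ are allowed. We call these \emph{$b$-tails}. Fix a genus, a number of markings and a degree, in the range of \S\ref{sec: moduli}. Let $\fS$ be the Artin stack of semistable quasimaps to $\PP^N$. It has open substacks
\[
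\Qup^+=\Qup^{b-1},\qquad\Qup=\Qup^b,
\]
where there are respectively no base points of length $b$ and no $b$-tails. Contracting the $b$-tails to base points defines $c\colon\fS\to\Qup$.

Put $M=(N+1)b-1$. Let $w_1,\dots,w_M$ be the list in which each of $1,\dots,b$ occurs $N+1$ times, with one copy of $1$ removed. Given functions $a_1,\dots,a_M$ on a scheme $U$, define
\begin{equation}\label{eq: model}
Y=\{a_\nu=\ell^{w_\nu}\tilde a_\nu\}\subseteq U\times\Aff^1_\ell\times\Aff^M_{\tilde a}.
\end{equation}
Let $\Gm$ act with weight $-1$ on $\ell$ and weight $w_\nu$ on $\tilde a_\nu$. In $[Y/\Gm]$, the locus $\ell\neq0$ is $U$, and the locus $\tilde a\neq0$ is the base change of a weighted blowup of $\Aff^M$.

\begin{lemma}\label{lem: local}
Let $q\in\Qup$ have $h$ base points of length $b$. Over an \'etale neighbourhood $U$ of $q$, the stack $\fS$ is the fibre product over $U$ of $h$ stacks of the form $[Y/\Gm]$. In each factor, $\ell$ is the smoothing parameter of the tail, and the base point of length $b$ is present exactly where $\tilde a=0$.
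\end{lemma}

\begin{proof}
After shrinking $U$, a $b$-tail can only be attached near one of the $h$ points, and at most one near each. The choices at different points are independent, so consider a single point. Choose coordinates on $\PP^N$ such that $y_0$ vanishes there to order exactly $b$. Choose a relative \'etale coordinate $\zeta$ on the curve, and trivialise $L$ so that $y_0$ is a monic polynomial of degree $b$ in $\zeta$. Translate $\zeta$ so that the coefficient of $\zeta^{b-1}$ vanishes.

A curve with a possible tail is given by $(\zeta-\zeta_0)\xi=\ell$, where $\xi$ is a coordinate on $\PP^1$. The pair $(\zeta_0,\ell)$ is taken modulo scaling and translation of $1/\xi$. The line bundle is the twist of $L$ with degree $b$ on the tail. Its sections near the tail are uniquely of the form
\[
F(\zeta)+\sum_{w=1}^b\tilde a_w\xi^w,
\quad\text{with contraction}\quad
(\zeta-\zeta_0)^bF(\zeta)+\sum_{w=1}^b\ell^w\tilde a_w(\zeta-\zeta_0)^{b-w}.
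\]
Lifting $y$ therefore amounts to writing its Taylor coefficient of order $b-w$ at $\zeta_0$ as $\ell^w\tilde a_w$, for $1\leq w\leq b$. Translating $1/\xi$ by $\tau$ changes the coefficient $\tilde a_1$ of $y_0$ by $b\tau$. We eliminate translations by setting this coefficient to zero, which forces $\zeta_0=0$. The remaining $M$ Taylor coefficients are the functions $a_\nu$, and the remaining symmetry is $\Gm$. The last assertion is read off from the displayed formulas.
\end{proof}

\begin{lemma}\label{lem: rank one}
Let $U$ be a scheme, or a quotient of a scheme by a torus, and let $Z\subseteq U$ be the zero locus of the $a_\nu$. For $\alpha\in A_\star([Y/\Gm])$ regard $\ell^!\alpha$ as an element of $A_\star([Z\times\Aff^M/\Gm])=A_\star(Z)[z]$. Then in $A_\star(U)$ we have
\[
c_\star\big(\alpha|_{\tilde a\neq0}\big)=\alpha|_{\ell\neq0}+\Res_z\frac{\ell^!\alpha}{-z\prod_\nu(w_\nu z)}.
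\]
\end{lemma}

\begin{proof}
By equivariant approximation we may assume that $U$ is a scheme. By excision, it suffices to treat classes supported on $\ell=0$, and one lift of each subvariety $U'\subseteq U$.

Let $\alpha$ be the pushforward of $P(z)\in A_\star(Z)[z]$. Then $\alpha|_{\ell\neq0}=0$ and $\ell^!\alpha=-zP(z)$. The claim is the formula for integration along a weighted projective space.

If $U'\not\subseteq Z$, lift it by taking the closure of its preimage in the locus $\ell\neq0$. The first two terms equal $[U']$. The residue is a class of dimension $\dim U'$ on $U'\cap Z$, so it is zero.

If $U'\subseteq Z$, lift it to $U'\times\Aff^1\times\{0\}$. The left side vanishes, and $\ell^!\alpha=\prod_\nu(w_\nu z)[U']$. The right side is $[U']-[U']$.
\end{proof}

\subsection{Boundary strata}
Let $Z_l$ be the space of $b$-stable quasimaps with $l$ additional markings $x_1,\dots,x_l$ and degree smaller by $lb$. Replacing these markings by base points of length $b$ gives a finite morphism $i_l\colon Z_l\to\Qup$.

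Let $\fE_l$ be the stack of semistable quasimaps with exactly $l$ $b$-tails, together with an ordering of these tails and a smooth point on each. The morphism $\fE_l\to\fS$ is an open part of the base change of a gluing morphism between smooth stacks of curves. We write $\gl_l^!$ for the resulting Gysin map.

Let $N_j$ be the cotangent line of the $j$th tail at its node, and put $z_j=c_1(N_j)$. The smoothing parameter of the node has class $-\psi_j-z_j$. On the tail, $y$ is a polynomial of degree at most $b$ in a coordinate $\xi$ that vanishes at the node, and its constant term is $y(x_j)$. Hence $\fE_l$ is the total space of the vector bundle
\[
\bigoplus_{j=1}^lV_j\to Z_l\times B\Gm^l,\qquad V_j=\bigoplus_{w=1}^b\big(L|_{x_j}\otimes N_j^{w}\big)^{\oplus N+1}.
\]
The morphism $\fE_l\to\Qup$ factors through $i_l$.

Let $S\to\Qup$ be a Deligne--Mumford stack of finite type, and denote base change to $S$ by a subscript. Then $A_\star(\fE_{l,S})=A_\star(Z_{l,S})[z_1,\dots,z_l]$. For $\alpha\in A_\star(\fS_S)$ define
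\[
R_l(\alpha)=i_{l\star}\Res_{z_1}\cdots\Res_{z_l}\Bigg(\prod_{j=1}^l\frac{z_j}{(-\psi_j-z_j)\,e(V_j)}\cap\gl_l^!\alpha\Bigg)\in A_\star(S).
\]
In particular $R_0$ is restriction to $\Qup$. The operators $R_l$ preserve dimension, and commute with proper pushforward and flat pullback in $S$.

\subsection{The residue formula}

\begin{proposition}\label{prop: residue}
For every $\alpha\in A_\star(\fS_S)$ we have
\[
c_\star\big(\alpha|_{\Qup^+}\big)=\sum_{l\geq0}\frac1{l!}R_l(\alpha).
\]
\end{proposition}

\begin{proof}
First let $S$ be a scheme over a chart $U$ as in Lemma~\ref{lem: local}. Apply Lemma~\ref{lem: rank one} to the $h$ factors in turn. The operations on different factors commute, so we obtain a sum over subsets of the factors, with a residue for each factor in the subset and restriction to $\ell\neq0$ for the others. Over $U$, a subset of size $l$ corresponds to $l!$ open and closed pieces of $\fE_l$. On each piece, the choice of points on the tails is an affine bundle, which does not affect Chow groups. The lines $L|_{x_j}$ and $T^\star_{x_j}$ are trivialised, so $\psi_j=0$ and $e(V_j)/z_j=\prod_\nu(w_\nu z_j)$. This proves the formula for such $S$.

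Now let $S$ be arbitrary. A semistable quasimap has infinitely many automorphisms exactly when it has a $b$-tail carrying a base point of length $b$. Let $\fF\to\fS$ be the finite morphism from the stack of quasimaps with a distinguished such tail. By excision, $A_\star(\fS_S)$ is spanned by classes of two kinds: fundamental classes of integral substacks that meet the Deligne--Mumford locus, and pushforwards from $\fF_S$.

Let $\alpha$ be of the first kind, of dimension $p$. The closure of its image in $S$ has dimension at most $p$, and we may replace $S$ by this closure. Both sides of the formula then lie in $A_p(S)$. Either this group is zero, or equality can be tested on an \'etale neighbourhood of the generic point. The latter case was treated above.

Let $\alpha$ be of the second kind. Its restrictions to $\Qup^+$ and $\Qup$ vanish, and we claim that $R_l(\alpha)=0$ for $l\geq1$. The pullback of $\fF$ to $\fE_l$ is the disjoint union of the loci $\fF_j$ on which the $j$th tail is the distinguished one. The $j$th smoothing parameter vanishes identically near the corresponding points of $\fF$. By the excess intersection formula, $\gl_l^!\alpha$ is a sum over $j$ of pushforwards from $\fF_j$ of multiples of $\psi_j+z_j$.

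On $\fF_j$ the $j$th tail is given by $y(x_j)(1+\tau\xi)^b$ with $\tau\in N_j$. Thus $\fF_j$ is a line bundle with Euler class $z_j$ over the locus $V_j=0$. Comparing zero sections shows that pushforward from $\fF_j$ to $\fE_l$ is multiplication by $e(V_j)/z_j$. The contribution of $\fF_j$ to the integrand of $R_l$ is therefore a polynomial in $z_j$, and has no residue.
\end{proof}

\section{Crossing a wall II: tails and subdivisions}\label{sec: tails}

\noindent We apply Proposition~\ref{prop: residue} to the logarithmic virtual class. Fix $b\geq1$ and a sequence $\bb$ of length $k$. Define $\fS_{\bb}$ in the same way as $\Qup^b_{\bb}$, with semistable quasimaps in place of $b$-stable ones. It is proper over the stack $\fS$ with $n+k$ markings and degree $\deg\beta_0$. Let $S\subseteq\Qup$ be the closed substack where the first $n$ markings map to their prescribed strata. Let $\alpha\in A_\star(\fS_S)$ be the pushforward of
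\[
\mu_{\bb}\cap[\fS_{\bb}]^{\vir},\qquad\mu_{\bb}=\mu_{\beta_1}\cdots\mu_{\beta_k}.
\]
The restrictions of $\alpha$ to $\Qup^+$ and $\Qup$ push forward to $\Omega^{b-1}(\bb)$ and $\Omega^b(\bb)$.

It remains to compute $\gl_l^!\alpha$. This is a sum over the sequences $\bg=(\gamma_1,\dots,\gamma_l)$ of classes of the tails, each of degree $b$. Fix $\bg$, and write $\bb\bg$ for the concatenation. In this section the symbols $x_j,t_{ij},m_j,\psi_j$ refer to the $l$ new punctures, and $d_{ij}=d_i(\gamma_j)$.

\subsection{The subdivision}
Let $\bar C$ be a logarithmic curve with $n+k+l$ markings, and let $\ell_1,\dots,\ell_l$ be sections of the characteristic sheaf of the base. Let $C$ be the curve obtained by attaching at each $x_j$ a rational component with smoothing parameter $\ell_j$, and moving the marking onto it.

Let $\fN$ be the stack of such data together with a logarithmic map $(f'_1,\dots,f'_r)$ from $C$ to $\cA^r$. We require the new markings to have contact order zero, and $\OO(f'_i)$ to have degree $d_{ij}$ on the $j$th new component whenever that component is present. Forgetting the new markings, without stabilising, is a smooth morphism $\fN\to\fM_{n+k}$. On the terms indexed by $\bg$, the map $\gl_l^!$ is pullback to $\fN$ followed by $\ell_1^!\cdots\ell_l^!$.

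The line bundle $\OO(\ell_j)$ has class $-\psi_j-z_j$ on the locus $\ell_j=0$. Let
\[
\fV\to\fP_{\bb\bg}\times B\Gm^l
\]
be the total space of the sum of the line bundles $\OO(m_j-\ell_j)$, taken over the positive $\gamma_j$. Let $v_j$ be the tautological section of the $j$th summand. Its class is
\begin{equation}\label{eq: v}
v_j=z_j+m_j+\psi_j.
\end{equation}

\begin{lemma}\label{lem: subdivision}
The part of $\gl_l^![\fP_{\bb}]$ indexed by $\bg$ is the proper pushforward from $\fV$ of the flat pullback of $[\fP_{\bb\bg}]$. Over $\fV$, the line bundles with section on $C$ have the following properties.
\begin{enumerate}
\item Their restrictions to $\bar C$ are the twists \eqref{eq: twist} that define $\fP_{\bb\bg}\to\fM(\cA^r)$.
\item Where all the $v_j$ vanish, the $i$th section is zero on the $j$th tail if $d_{ij}\neq0$, and constant if $d_{ij}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
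Let $\delta_j$ be the piecewise linear function on $C$ that has slope $1$ along the $j$th new edge, equals $\ell_j$ beyond it, and is zero elsewhere. The degree condition says that $f_i'$ has slope $-d_{ij}$ along this edge. Hence
\[
f_i=f'_i+\sum_jd_{ij}\delta_j
\]
is pulled back from $\bar C$, and defines a logarithmic map with contact order zero at each $x_j$. Conversely, given $f_i$, the function $f'_i$ is a section of the characteristic sheaf exactly when its values on the new components are. So $\fN$ is the subfunctor of $\fM_{n+k+l}\times\cA^l$ defined by the inequalities
\[
t_{ij}-d_{ij}\ell_j\geq0.
\]
These are automatic if $d_{ij}\leq0$.

Let $\fN^\dagger$ be the fine and saturated base change of $\fN$ to $\fM^\dagger_{\bb\bg}$. The heights of the original $k$ punctures are the same on $C$ and $\bar C$. Therefore $\fN^\dagger$ is proper and birational over $\fN\times_{\fM_{n+k}}\fM^\dagger_{\bb}$, and the divisors attached to those punctures agree.

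On $\fM^\dagger_{\bb\bg}$ we have $t_{ij}\geq d_{ij}m_j$ whenever $d_{ij}>0$, and locally equality holds for some such $i$. By saturation, the inequalities for a positive $\gamma_j$ are equivalent to the single inequality $m_j-\ell_j\geq0$. Thus $\fN^\dagger$ is obtained from $\fM^\dagger_{\bb\bg}$ by choosing a decomposition
\[
m_j=\ell_j+v_j
\]
for each positive $\gamma_j$, and an arbitrary $\ell_j$ for the others. The addition map $\cA^2\to\cA$ is flat, integral and saturated, so this is an ordinary fibre product of stacks. In terms of sections of line bundles, $\fN^\dagger$ is cut out by the equations $\ell_jv_j=m_j$ in the space where $\ell_j$ and $v_j$ are free, and its fundamental class is the associated Gysin class. Applying the $\ell_j^!$ turns these equations into $m_j=0$ and leaves the $v_j$ free. Applying also the Gysin maps of the original punctures gives the first assertion.

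The restriction of $\OO(\delta_j)$ with its section to $\bar C$ is the divisor $x_j$, which gives (1). For (2), the value of $f_i'$ on the $j$th tail is $t_{ij}-d_{ij}\ell_j$. If $d_{ij}>0$ this is at least $d_{ij}v_j$, so the section vanishes with $v_j$. If $d_{ij}\leq0$ the claim holds because of the degree of the line bundle.
\end{proof}

\subsection{Splitting the virtual class}

\begin{lemma}\label{lem: split}
The part of $\gl_l^!\alpha$ indexed by $\bg$ is the pushforward of
\[
\mu_{\bb}\prod_{j=1}^le(V_j)\,I^{\log}_{\gamma_j}(z_j)\cap[\Qup^b_{\bb\bg}]^{\vir}.
\]
\end{lemma}

\begin{proof}
The tails carry none of the original markings, so $\mu_{\bb}$ restricts to the same expression on $\Qup^b_{\bb\bg}$. We omit it.

Let $\cY\to\fV$ be the stack of semistable quasimaps to $X$ lifting the given map $C\to\cA^r$, whose $b$-tails are exactly the $l$ new components, with classes $\bg$. Give it the virtual pullback of the class on $\fV$. Virtual pullback commutes with $\gl_l^!$ and with proper pushforward. By Lemma~\ref{lem: subdivision}, the class that we want is the pushforward of $[\cY]^{\vir}$.

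By part (1) of that lemma, restriction to $\bar C$ maps $\cY$ to $\Qup^b_{\bb\bg}$. So $\cY\to\fE_l$ factors through the pullback of $\bigoplus V_j$ to $\Qup^b_{\bb\bg}\times B\Gm^l$. Both $\cY$ and this pullback are proper over $\fE_l$, so the morphism between them is proper. Let
\[
\eta\in A_\star(\Qup^b_{\bb\bg})[z_1,\dots,z_l]
\]
be the pushforward of $[\cY]^{\vir}$.

Let $\cY_0\subseteq\cY$ be the locus where all the $v_j$ vanish, with the virtual pullback of $[\fP_{\bb\bg}]$. By \eqref{eq: v}, its class pushes forward to
\begin{equation}\label{eq: eta}
\prod_{\gamma_j\text{ positive}}(z_j+m_j+\psi_j)\cap\eta.
\end{equation}
By part (2) of Lemma~\ref{lem: subdivision}, the tails over $\cY_0$ are precisely the quasimaps considered in \S\ref{sec: I}. Thus
\[
\cY_0=\Qup^b_{\bb\bg}\times_{\prod X_{\gamma_j}}\prod_j[\cT_{\gamma_j}/\Gm].
\]
Write $T_j$ for the $j$th tail, and tensor the sequence
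\[
0\to\bigoplus_j\OO_{T_j}(-x_j)\to\OO_C\to\OO_{\bar C}\to0
\]
with $u^\star\TT$. This gives a compatible triangle relating the obstruction theories of $\cY_0$, of $\Qup^b_{\bb\bg}$, and of the morphisms $\cT_{\gamma_j}\to X_{\gamma_j}$. By functoriality, $[\cY_0]^{\vir}$ is the Gysin pullback of $[\Qup^b_{\bb\bg}]^{\vir}\times\prod_j[\cT_{\gamma_j}]^{\vir}$ along the diagonal of the smooth variety $\prod X_{\gamma_j}$.

The bundle $V_j$ is pulled back from $X_{\gamma_j}\times B\Gm$. The morphism from $\cT_{\gamma_j}$ to its total space is proper and equivariant, and sends the fixed locus into the zero section. By virtual localisation~\cite{GP99,CKL17}, the class $[\cT_{\gamma_j}]^{\vir}$ pushes forward to $e(V_j)J_{\gamma_j}(z_j)$. Hence \eqref{eq: eta} equals
\[
\prod_je(V_j)J_{\gamma_j}(z_j)\cap[\Qup^b_{\bb\bg}]^{\vir}.
\]
Each factor $z_j+m_j+\psi_j$ is invertible as a Laurent series. Dividing by these factors gives $\eta$.
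\end{proof}

\subsection{The wall-crossing formula}

\begin{proposition}\label{prop: wall}
Summing over sequences $\bg$ of $l$ effective classes of degree $b$, we have
\[
\Omega^{b-1}(\bb)=\sum_{l\geq0}\frac{(-1)^l}{l!}\sum_{\bg}\Omega^b(\bb\bg).
\]
\end{proposition}

\begin{proof}
Substitute Lemma~\ref{lem: split} into the definition of $R_l$. The classes $e(V_j)$ cancel, and the $j$th tail contributes
\[
\Res_z\frac{zI^{\log}_{\gamma_j}(z)}{-\psi_j-z}=-\big[zI^{\log}_{\gamma_j}(z)\big]_+\Big|_{z=-\psi_j}=-\mu_{\gamma_j}.
\]
Apply Proposition~\ref{prop: residue} and push forward to $\Qup_0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm: main} and~\ref{thm: X}]
On symmetric functions $\Omega$ of sequences of classes, define
\[
(\partial_b\Omega)(\bb)=\sum_{\deg\gamma=b}\Omega(\bb\gamma).
\]
These operators commute, and are nilpotent on the functions $\Omega^b$. Proposition~\ref{prop: wall} reads $\Omega^{b-1}=\exp(-\partial_b)\,\Omega^b$. Put $\partial=\sum_b\partial_b$. Crossing all the walls gives $\Omega^0=\exp(-\partial)\,\Omega^\infty$, and hence $\Omega^\infty=\exp(\partial)\,\Omega^0$. Evaluate both identities on the empty sequence.
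\end{proof}

\section{Fano and Calabi--Yau pairs}

\subsection{Degree counts}

\begin{proof}[Proof of Theorem~\ref{thm: Y}]
The series $zI^{\log}_\gamma(z)$ is homogeneous. Its degree is $-\cc(\gamma)$ if $\gamma$ is positive, and $1-\cc(\gamma)$ otherwise. By hypothesis this is negative, so the polynomial part vanishes and every $\mu_\gamma$ is zero. Theorem~\ref{thm: main} gives $\Omega^\infty(\varnothing)=\Omega^0(\varnothing)$. The evaluation maps and cotangent classes are defined on $\Qup_0$, so the invariants agree by the projection formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: Z}]
Let $H$ be the hyperplane class. The formula for the $I$-function of a complete intersection~\cite{CFK14} and Lemma~\ref{lem: nef} give
\[
J_b(z)=\frac{\prod_a\prod_{w=1}^{g_ab}(g_aH+wz)\ \prod_i\prod_{w=1}^{e_ib}(e_iH+wz)}{\prod_{w=1}^b(H+wz)^{N+1}}.
\]
This has degree zero, and every nonzero effective class is positive. So the polynomial part of $zJ_b(z)/(z+m+\psi)$ is the constant $J_b(\infty)$, which is the stated number. Since $d_i(b)=e_ib$, we have $m=\frac1b\min_i(t_i/e_i)$.
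\end{proof}

\subsection{Examples}

\begin{example}\label{ex: sharp}
Let $X=\PP^1$ and let $D$ be the smooth divisor $y_0y_1=0$, so that $\cc=0$. Take genus zero, degree one, and two markings with contact orders $(2,0)$. There are no logarithmic stable maps, because each point of $D$ would require its own marking of positive contact order.

For quasimaps, place the markings at $\zeta=0,\infty$. We must solve $y_0y_1=t\zeta^2$, where $y_0$ and $y_1$ are linear and have no common zero at the markings. The solutions form two reduced points. At each, $t$ and one of the $y_i$ vanish identically. The quasimap invariant is $2$, so Theorem~\ref{thm: Y} does not extend to $\cc=0$.

The formula accounts for the difference. The only correction has a single puncture, and $\mu_1=2$. Its domain is a three-pointed rational curve, which is contracted to one of the two points of $D$. Since $m=t/2$, each point counts with weight $1/2$. The correction is $2\cdot2\cdot\frac12=2$.
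\end{example}

\begin{example}
Let $D$ be smooth and $d=d_1(\gamma)>0$. By \eqref{eq: twist}, the height $t$ of the puncture has class $D-d\psi$, so $m+\psi=D/d$. The denominator of \eqref{eq: intro I} cancels the last factor of the numerator, leaving
\[
I^{\log}_\gamma(z)=d\cdot I_\gamma(z)\prod_{w=1}^{d-1}(D+wz).
\]
The factor $d$ is absorbed by $m^!=\frac1d\,t^!$. What remains is the coefficient of the relative $I$-function of~\cite{FTY19}, inserted at a point of contact order $-d$.
\end{example}

\begin{remark}
Suppose that $r=2$, that $d_1(\gamma)$ and $d_2(\gamma)$ are positive, and that $\cc(\gamma)=0$. In the $I$-function of the multi-root stack~\cite{TY23}, the class $\gamma$ first appears in order $z^{-2}$, so it does not enter the mirror map. In the logarithmic theory it appears in order $z^{-1}$, through the exceptional divisor $m$ on the subdivision of $\cA^2$. This divisor pushes forward to zero on $\cA^2$. However, the relation $(m-t_1/d_1)(m-t_2/d_2)=0$ shows that $m^2$ pushes forward to $-t_1t_2/d_1d_2$, and two punctures on one component have the same heights. The insertion therefore cannot be replaced by its pushforward, and the subdivision is a necessary part of the formula.
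\end{remark}

\end{document}
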